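\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\topk}{\mathsf{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{Water-Filling with a Rising Floor is Asymptotically\\ Minimax Optimal on Unrelated Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When a divisible job has the same size on every machine that can run it, water-filling is an exactly minimax optimal load balancing policy, and its competitive ratio for makespan on $n$ machines is the harmonic number $H_n$. When sizes depend on the machine, the optimal ratio has been known only up to a constant factor since the early 1990s.

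We determine this ratio, together with the order of its second term. It is $\ln n+\Theta(\sqrt{\ln n})$ for divisible jobs and for randomized policies with indivisible jobs. It is $\log_2 n+\Theta(\sqrt{\log n})$ for deterministic policies with indivisible jobs. The best earlier upper bounds we know are larger by a factor of at least $e$. Our divisible and deterministic upper bounds hold for arbitrary sets of feasible load vectors, which includes online routing.

The square-root term is the price of not knowing the optimum in advance, a price that water-filling does not pay in the equal-size model. We also determine, up to constants, the trade-off between makespan and average load, and it shows that no single policy is optimal for both. The upper bounds come from one variant of water-filling, in which a slowly rising floor replaces the usual guess-and-double step.
\end{abstract}

\section{Introduction}

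A scheduler that receives jobs one at a time must place each job before it learns how much work is still to come, or where that work can run. Suppose each job is divisible and has the same size on all machines that can run it. Then the worst-case theory is complete. Banerjee, Deo-Campo Vuong and Kleinberg~\cite{BDK26a} proved that \emph{water-filling}, which always serves the least loaded eligible machines, is exactly minimax optimal for all balance-promoting objectives at once. If perfect balance at load $1$ is possible in hindsight, its worst load vector is the harmonic profile $(H_n,H_n-H_1,\dots,H_n-H_{n-1})$. A policy gains nothing from being told the objective or the optimal load. The same authors extended this to polymatroid constraints, and noted that richer constraints have admitted only approximate or objective-dependent guarantees~\cite{BDK26b}.

The basic richer model is \emph{unrelated machines}, where a job has an arbitrary size on each machine. Here even makespan has been understood only up to a constant factor. The lower bounds are $\ln n$ for randomized or fractional policies and $\log_2 n$ for deterministic ones~\cite{ANR95}, and they do not use machine-dependent sizes at all. The best upper bounds we know are at least $e$ times larger~\cite{AAFPW97,Car08}. This leaves two questions. Is the harmonic bound still the right answer under general constraints? And does a policy still lose nothing by knowing nothing about the instance? We show that the harmonic bound is correct to leading order, and that the error term is precisely the cost of not knowing the optimum.

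\subsection{Overview of Results and Techniques}

Our main result, Theorem~\ref{thm:main}, gives the optimal competitive ratio for makespan on unrelated machines in the three standard models. In each it finds the leading constant and the order of the second term; see Table~\ref{tab}. For divisible requests the upper bound needs no structure beyond convexity, and it controls the whole load vector. Theorem~\ref{thm:profile} shows that the load is weakly majorized by a small perturbation of the harmonic profile.

The exact statements of~\cite{BDK26a} fail on unrelated machines in two ways. First, foreknowledge helps: a policy that is told the optimum is $(1+\ln n)$-competitive, while one that is not must lose a further $\Omega(\sqrt{\ln n})$. Second, objectives conflict: a policy with makespan ratio $(1+\eta)\ln n$ must sometimes have average load $\Omega(1/\eta)$ times the optimal makespan, and this is tight (Theorem~\ref{thm:tradeoff}).

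Earlier upper bounds lose a constant factor for one of two reasons. Exponential weights are nearly optimal once the optimum is known, but guessing it by doubling costs a constant factor. Greedily minimizing an $\ell_p$ norm needs no guess, but its guarantee for divisible jobs is $p\,n^{1/p}\ge e\ln n$.

Our policy keeps exponential weights and never resets them. It measures each job against the optimum $\Lambda$ of the jobs seen so far, and it raises all weights along a common floor $\Lambda^z$. The analysis compares the policy with the hindsight optimum of \emph{every} prefix. These comparisons show that the total weight stays within a factor $O(z^2)$ of the total floor. The floor then converts this into a bound on loads, of roughly $(1+1/z)\ln n+z$ times the optimum. The best choice is $z=\sqrt{\ln n}$.

For the lower bounds, the adversary plays the classical hard instance repeatedly, on fresh machines and at a slowly growing scale. Each job may also be \emph{spilled}, at a price, onto the machines not yet used. In hindsight only the last few rounds are large enough to need this reserve, so the reserve can absorb a fraction $\Theta(1/\sqrt{\ln n})$ of each of them. An online policy cannot tell which rounds are the last. Whatever it spills accumulates on the machines that later rounds will use.

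We do not determine the constant in front of the square root; for divisible jobs it lies in $[\sqrt2,2]$. Our sharp ratios cover makespan and the top-$k$ norms, not all Schur-convex objectives. Our randomized policy uses an online discrepancy algorithm that we do not claim is efficient.

\subsection{Related Work}

\noindent\textbf{Water-Filling and Majorization.}
Our starting point is~\cite{BDK26a}. Its successors treat polymatroid requests, both divisible~\cite{BDK26b} and indivisible~\cite{D26}. In those models some hindsight allocation is best for all objectives simultaneously. On unrelated machines this is false, so we compare with the optimum for a named objective.

\medskip\noindent\textbf{Online Load Balancing and Routing.}
Azar, Naor and Rom~\cite{ANR95} treated restricted assignment. Our lower bounds use their two hard instances as building blocks; the triangular one goes back to~\cite{KVV90}. Aspnes, Azar, Fiat, Plotkin and Waarts~\cite{AAFPW97} obtained $O(\log n)$ for unrelated machines and routing, using exponential costs and doubling. Awerbuch et al.~\cite{AAGKKV95} analyzed the greedy policy for $\ell_p$ norms. Caragiannis~\cite{Car08} made that analysis tight and deduced the deterministic makespan bound $e\log_2 n$.

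\medskip\noindent\textbf{General Norms.}
Kesselheim, Molinaro and Singla~\cite{KMS23,KMS24} treat general norms through potentials with stable or monotone gradients. With Patton, they recently gave a minimax approach that first reduces to a bounded optimum~\cite{KMPS26}. These works cover far more objectives than we do, up to constant or logarithmic factors. Comparing a greedy step with the offline choice at final prices, as in Proposition~\ref{prop:compare}, is standard in this literature.

\medskip\noindent\textbf{Unknown Optima and Online Rounding.}
The constant factor lost by doubling is unavoidable in online bidding~\cite{CKNY08}. Here it turns out to be only a lower-order loss. Our floor resembles the fixed-share update for tracking experts~\cite{HW98}. For rounding we use the online discrepancy theorem of Kulkarni, Reis and Rothvoss~\cite{KRR24}, applied one binary digit at a time as in~\cite{LSV86}, together with the pruned relaxation of~\cite{LST90}.

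\section{Preliminaries}

Write $[n]=\{1,\dots,n\}$, $H_n=\sum_{i\le n}1/i$ with $H_0=0$, and $(x)^+=\max(x,0)$. The unit vectors are $e_i$, and $\mathbf 1$ is the all-ones vector. For $x\in\R^n$, let $\topk_k(x)$ be the \emph{average} of the $k$ largest entries of $x$. Thus $\topk_1$ is the makespan and $\topk_n$ is the average load.

\subsection{Setting and Problem Statement}

A \emph{request} is a nonempty compact set $K_t\subseteq\R^n_{\ge0}$. A policy must choose $x_t\in K_t$ before it learns whether another request will come. Its load is $\ell_t=\sum_{u\le t}x_u$, and $\ell$ denotes the final load. A sequence is \emph{divisible} if all its requests are convex, and \emph{indivisible} if all are finite.

A job on \emph{unrelated machines} is a vector $p\in(0,\infty]^n$ with at least one finite entry. As an indivisible request it is $\{p(i)e_i:p(i)<\infty\}$. As a divisible request it is the convex hull of that set. The job has \emph{restricted assignment} if its finite entries are all equal; this is the model of~\cite{BDK26a}. Routing a call in a network with $n$ edges is an indivisible request with one vector per path, listing the congestion that the path adds to each edge.

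Let $\opt_k=\min\{\topk_k(\sum_t y_t):y_t\in K_t\}$ and $\opt=\opt_1$, so $\opt_k\le\opt$. A policy is \emph{$r$-competitive for $\topk_k$} if $\E\,\topk_k(\ell)\le r\cdot\opt_k$ on every sequence that is fixed before the policy's random choices. We study three optimal ratios for makespan on $n$ unrelated machines:
\begin{itemize}
\item $\CR^{\rm div}_n$, for divisible jobs and randomized policies;
\item $\CR^{\rm rand}_n$, for indivisible jobs and randomized policies;
\item $\CR^{\rm det}_n$, for indivisible jobs and deterministic policies.
\end{itemize}

\subsection{Majorization and the Harmonic Profile}

We say that $x$ is \emph{weakly majorized} by $y$, and write $x\preceq_w y$, if $\topk_k(x)\le\topk_k(y)$ for all $k$. For nonnegative vectors this implies $g(x)\le g(y)$ for every nondecreasing Schur-convex $g$. The \emph{harmonic profile} is the vector $\mathbf h$ with $\mathbf h(i)=H_n-H_{i-1}$. It satisfies
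\begin{equation}\label{eq:harm}
\topk_k(\mathbf h)=1+H_n-H_k\ \ge\ \ln(n/k).
\end{equation}

\begin{fact}[Consequence of {\cite[Lemmas 1, 2 and Theorem 3]{BDK26a}}]\label{fact:wf}
For divisible jobs with restricted assignment, water-filling has $\ell\preceq_w\opt\cdot\mathbf h$. For every policy there is such an instance with optimal load vector $\mathbf 1$ on which $\mathbf h\preceq_w\E\,\ell$.
\end{fact}

We use Fact~\ref{fact:wf} only for comparison. Our proofs pass from exponential moments to majorization through Jensen's inequality:
\begin{equation}\label{eq:jensen}
\topk_k(x)\le\ln\Big(\frac1k\sum_{i}e^{x(i)}\Big)\qquad\text{for all }x\in\R^n .
\end{equation}

\subsection{Water-Filling with a Rising Floor}

The policy keeps a running lower bound on the optimum. For a divisible sequence put $\widehat K_u(\Lambda)=K_u$. For an indivisible sequence put $\widehat K_u(\Lambda)=\mathrm{conv}\{y\in K_u:\|y\|_\infty\le\Lambda\}$.

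\begin{definition}[Scale]
The \emph{scale} $\Lambda_t$ is the least $\Lambda$ for which there are $y_u\in\widehat K_u(\Lambda)$, for $u\le t$, with $\|\sum_{u\le t}y_u\|_\infty\le\Lambda$. We call such vectors a \emph{witness} at time $t$.
\end{definition}

The scale is nondecreasing in $t$ and is at most $\opt$. While it is zero, each request contains the zero vector, which the policy selects. We discard those requests, so $\Lambda_1>0$, and we set $\Lambda_0=0$.

\begin{definition}[Rising-floor policy]\label{def:policy}
The parameters are $\lambda\in(0,1]$ and $z\ge2$. Start with weights $w_0=0\in\R^n$. At request $t$, given a choice set $X_t$, do the following.
\begin{enumerate}
\item \emph{Raise the floor:} set $w_t^-(i)=w_{t-1}(i)+\Lambda_t^z-\Lambda_{t-1}^z$ for all $i$.
\item \emph{Fill:} choose $x_t\in X_t$ to minimize $\sum_i w_t^-(i)\,e^{\lambda x(i)/\Lambda_t}$.
\item \emph{Update:} set $w_t(i)=w_t^-(i)\,e^{\lambda x_t(i)/\Lambda_t}$ for all $i$.
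\end{enumerate}
\end{definition}

If the scale never changes, then $w_t(i)$ is proportional to $e^{\lambda\ell_t(i)/\Lambda_t}$. On divisible jobs with restricted assignment the policy is then exactly water-filling. For unrelated machines and for routing, $\Lambda_t$ is computed by linear programming. For indivisible requests of these two kinds, the fill step is a choice of the cheapest machine or a shortest path.

For $c\in\{1,2\}$ define
\[
\mu_c=1-\frac{c}{z+1}-\frac1{(z+1)^2}\in(0,1).
\]
We run the policy in three modes.
\begin{center}
\begin{tabular}{llll}
(D) & divisible requests, & $X_t=K_t$, & $\lambda=\mu_1$;\\
(I) & indivisible requests, & $X_t=K_t$, & $\lambda=\ln(1+\mu_2)$;\\
(P) & indivisible requests, & $X_t=\widehat K_t(2\Lambda_t)$, & $\lambda=\mu_2$.
\end{tabular}
\end{center}
Mode (P) produces a pruned fractional solution, which we later round.

\section{Main Results}

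\subsection{Minimax Ratios on Unrelated Machines}

\begin{theorem}[Optimal Ratios for Makespan]\label{thm:main}
As $n\to\infty$, the following bounds hold up to additive $O(\log\log n)$ terms:
\begin{align*}
\ln n+\sqrt{2\ln n}\ &\le\ \CR_n^{\rm div}\ \le\ \ln n+2\sqrt{\ln n},\\
\ln n+\sqrt{2\ln n}\ &\le\ \CR_n^{\rm rand}\ \le\ \ln n+2\sqrt{2\ln n},\\
\log_2 n+\sqrt{\log_2 n}\ &\le\ \CR_n^{\rm det}\ \le\ \log_2 n+\tfrac{2}{\ln2}\sqrt{\log_2 n}.
\end{align*}
The first upper bound is achieved deterministically and holds for all divisible sequences. The third holds for all indivisible sequences, and in particular for online routing on $n$ edges.
\end{theorem}

\begin{table}[ht]
\centering\small
\begin{tabular}{lccc}
\toprule
Model & Earlier lower bound & Earlier upper bound & Theorem~\ref{thm:main}\\
\midrule
Divisible & $H_n$ & $e\ln n$ & $\ln n+\Theta(\sqrt{\ln n})$\\
Indivisible, randomized & $H_n$ & $O(\log n)$ & $\ln n+\Theta(\sqrt{\ln n})$\\
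Indivisible, deterministic & $\log_2 n$ & $e\log_2 n$ & $\log_2 n+\Theta(\sqrt{\log n})$\\
\bottomrule
\end{tabular}
\caption{\small\em Competitive ratios for makespan on $n$ unrelated machines.}\label{tab}
\end{table}

The upper bounds follow from two lemmas. The first bounds an exponential moment of the loads.

\begin{lemma}[Exponential Moment]\label{lem:moment}
In each of the modes (D), (I) and (P), at every time $t$,
\[
\sum_{i\in[n]}\exp\big(\lambda\,\ell_t(i)/\Lambda_t\big)\le(z+1)^2e^z\,n .
\]
\end{lemma}

The second says that a fractional schedule can be rounded online with an error of the order of a single job. Recall the subgaussian norm $\|Y\|_{\psi_2}=\inf\{s>0:\E\exp(Y^2/s^2)\le2\}$.

\begin{lemma}[Online Rounding]\label{lem:round}
Let fractional assignments of jobs to unrelated machines be fixed in advance and revealed online, together with nondecreasing numbers $\Lambda_t>0$. Suppose job $t$ uses only machines on which its size is at most $2\Lambda_t$. There is a randomized online assignment of whole jobs whose load $\ell'_t$ and the fractional load $\ell_t$ satisfy $\|\ell'_t(i)-\ell_t(i)\|_{\psi_2}\le120\Lambda_t$ for all $i$ and $t$.
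\end{lemma}

We prove Lemma~\ref{lem:moment} in Section~\ref{sec:upper}, Lemma~\ref{lem:round} in Section~\ref{sec:round}, and the lower bounds in Section~\ref{sec:lower}.

\subsection{How Far Universality Extends}

The next theorem is the counterpart of Fact~\ref{fact:wf} for arbitrary convex constraints.

\begin{theorem}[Harmonic Profile]\label{thm:profile}
For every $z\ge2$ and every divisible sequence, mode (D) has
\[
\ell\ \preceq_w\ \opt\cdot\big((1+2/z)\,\mathbf h+5z\,\mathbf 1\big).
\]
More precisely, $\topk_k(\ell)\le\big((1+2/z)\ln(n/k)+5z\big)\opt$ for all $k\in[n]$.
\end{theorem}

Take $z=2/\eta$ with $(\ln n)^{-1/2}\le\eta\le1$. Then the makespan is at most $(1+11\eta)\ln n\cdot\opt$ and the average load is at most $(10/\eta)\opt$. Water-filling faces no such trade-off under restricted assignment. On unrelated machines it is unavoidable.

\begin{theorem}[Makespan Against Average Load]\label{thm:tradeoff}
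Let $n$ be sufficiently large and let $(\ln n)^{-1/2}\le\eta\le1/6$. Suppose a policy for divisible jobs on unrelated machines guarantees $\E\,\topk_1(\ell)\le(1+\eta)\ln n\cdot\opt$ and $\E\,\topk_n(\ell)\le B\cdot\opt$. Then $B\ge1/(288\eta)$.
\end{theorem}

Choosing the smallest size for each job gives $B=1$. So a policy that is optimal for makespan is worse than this by a factor $\Omega(\sqrt{\ln n})$ for average load.

The sharp ratio also holds for each top-$k$ norm measured against its own optimum.

\begin{theorem}[Top-$k$ Norms]\label{thm:topk}
Let $L=\ln(n/k)\to\infty$. Some deterministic policy is $(L+2\sqrt{2L}+O(\ln L))$-competitive for $\topk_k$ on all divisible sequences. On unrelated machines with divisible jobs, every policy has ratio at least $L+\sqrt{2L}-O(\ln L)$.
\end{theorem}

The square root disappears if the optimum is known. The following proposition uses a standard potential argument, and we include it only for contrast. By Fact~\ref{fact:wf} and~\eqref{eq:harm}, it is optimal up to an additive $1$.

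\begin{proposition}[Known Optimum]\label{prop:known}
A policy that is given a number $\Lambda\ge\opt_k$ in advance can guarantee $\topk_k(\ell)\le(1+\ln(n/k))\Lambda$ on every divisible sequence.
\end{proposition}

Proposition~\ref{prop:known} and the upper bound of Theorem~\ref{thm:topk} are proved in Appendix~\ref{app}.

\section{Rising Floors and Exponential Moments}\label{sec:upper}

\subsection{Proof Overview and Definitions}

Weights never decrease. They grow through the floor and through the policy's own choices. Define
\[
W_t=\sum_i w_t(i),\qquad G_t=\sum_i\big(w_t(i)-w_t^-(i)\big),\qquad S_t=\sum_{u\le t}G_u .
\]
Then $W_t=n\Lambda_t^z+S_t$. We show first that a machine's weight, relative to the floor, bounds its load. We then compare the increments $G_u$ with a witness at an arbitrary later time. Finally we combine these comparisons to show that $W_t$ stays close to $n\Lambda_t^z$.

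\subsection{From Weights to Loads}

\begin{proposition}[Weights Bound Loads]\label{prop:load}
For all $i$ and $t$, we have $\lambda\ell_t(i)/\Lambda_t\le z+\ln\big(w_t(i)/\Lambda_t^z\big)$.
\end{proposition}

\begin{proof}
Fix $v\in(0,\Lambda_t)$, and let $u_0$ be the first index with $\Lambda_{u_0}>v$. Then $w_{u_0}^-(i)\ge\Lambda_{u_0}^z>v^z$. Later floor steps only increase the weight, so
\[
\lambda\sum_{u\le t:\ \Lambda_u>v}\frac{x_u(i)}{\Lambda_u}\ \le\ \ln w_t(i)-z\ln v .
\]
Integrate over $v\in(0,\Lambda_t)$. Request $u$ is counted on an interval of length $\Lambda_u$, so the left side integrates to $\lambda\ell_t(i)$. The right side integrates to $\Lambda_t(\ln w_t(i)-z\ln\Lambda_t+z)$.
\end{proof}

\subsection{The Growth of the Total Weight}

\begin{proposition}[Comparison with a Prefix]\label{prop:compare}
Let $c=1$ in mode (D), and $c=2$ in modes (I) and (P). For every $t$,
\begin{equation}\label{eq:compare}
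S_t-c\sum_{u\le t}\Big(1-\frac{\Lambda_u}{\Lambda_t}\Big)G_u\ \le\ \mu_c W_t .
\end{equation}
\end{proposition}

\begin{proof}
Fix a witness $(y_u)_{u\le t}$ at time $t$, and put $v_u=\Lambda_u/\Lambda_t\in(0,1]$. The witness satisfies
\begin{equation}\label{eq:witness}
\sum_{u\le t}\ip{w_t}{y_u}\le\Lambda_tW_t .
\end{equation}
The left side of~\eqref{eq:compare} is $\sum_u v_uG_u$ if $c=1$, and $\sum_u(2v_u-1)G_u$ if $c=2$.

Suppose $X_u$ is convex. The gradient of the fill objective at $x_u$ is $(\lambda/\Lambda_u)w_u$. Optimality therefore gives $\ip{w_u}{x_u}\le\ip{w_u}{y}$ for all $y\in X_u$. Using $e^a-1\le ae^a$ and $w_u\le w_t$, we get
\begin{equation}\label{eq:step}
\Lambda_uG_u\le\lambda\ip{w_u}{x_u}\le\lambda\ip{w_t}{y}\qquad\text{for all }y\in X_u .
\end{equation}

\emph{Mode (D).} Here $y_u\in X_u$. Sum~\eqref{eq:step} over $u$ and apply~\eqref{eq:witness}. This gives $\sum_uv_uG_u\le\lambda W_t=\mu_1W_t$.

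\emph{Mode (P).} If $v_u\ge1/2$, then $y_u\in\widehat K_u(\Lambda_t)\subseteq X_u$. Summing~\eqref{eq:step} over these $u$ gives $\sum_{u:v_u\ge1/2}v_uG_u\le\mu_2W_t$. Now $2v_u-1\le v_u$ for these $u$, and $2v_u-1<0$ for the others, so~\eqref{eq:compare} follows.

\emph{Mode (I).} Let $v_u\ge1/2$ and put $s=1/v_u\in[1,2]$. For any $y\in K_u$ with $\|y\|_\infty\le\Lambda_t$, the choice of $x_u$ and convexity of the exponential give
\[
G_u\le\sum_iw_u^-(i)\big(e^{\lambda y(i)/\Lambda_u}-1\big)\le\big(e^{\lambda s}-1\big)\frac{\ip{w_t}{y}}{\Lambda_t}.
\]
The right side is linear in $y$, so the bound also holds for $y=y_u$. Since $\lambda\le1$,
\[
(2v_u-1)(e^{\lambda s}-1)=(2-s)\int_0^\lambda e^{as}\,da\le e^{-(s-1)}\,e^{\lambda(s-1)}\int_0^\lambda e^{a}\,da\le e^\lambda-1=\mu_2 .
\]
Hence $(2v_u-1)G_u\le\mu_2\ip{w_t}{y_u}/\Lambda_t$. This is trivially true when $v_u<1/2$. Sum over $u$ and apply~\eqref{eq:witness}.
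\end{proof}

We state the next step with a slightly weaker hypothesis than~\eqref{eq:compare}, for use in Appendix~\ref{app}.

\begin{proposition}[The Weight Tracks the Floor]\label{prop:growth}
Let $c\in\{1,2\}$ and $C=1+(z+1)^2\mu_c$, so that $C\le(z+1)^2$. Let $\Lambda_t>0$ be nondecreasing, let $G_t\ge0$, and let $S_t=\sum_{u\le t}G_u$. Suppose that for all $t$,
\[
S_t-c\sum_{u\le t}\Big(1-\frac{\Lambda_u}{\Lambda_t}\Big)G_u\le\mu_c\max\{n\Lambda_t^z+S_t,\ Cn\Lambda_t^z\}.
\]
Then $n\Lambda_t^z+S_t\le Cn\Lambda_t^z$ for all $t$.
\end{proposition}

\begin{proof}
Suppose the conclusion first fails at time $t$. Then the maximum at time $t$ equals its first argument. For $0<v<\Lambda_t$ put $S(v)=\sum_{u\le t:\Lambda_u\le v}G_u$. This is either zero or equal to $S_u$ for some $u<t$ with $\Lambda_u\le v$. Thus $S(v)\le(C-1)nv^z$, and
\[
\sum_{u\le t}\Big(1-\frac{\Lambda_u}{\Lambda_t}\Big)G_u=\frac1{\Lambda_t}\int_0^{\Lambda_t}S(v)\,dv\le\frac{(C-1)n\Lambda_t^z}{z+1}.
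\]
Substitute this in the hypothesis and use $\mu_c=(C-1)/(z+1)^2$:
\[
(1-\mu_c)S_t\le(C-1)n\Lambda_t^z\Big(\frac1{(z+1)^2}+\frac c{z+1}\Big)=(1-\mu_c)(C-1)n\Lambda_t^z .
\]
So the conclusion holds at time $t$, a contradiction.
\end{proof}

\subsection{Deterministic Upper Bounds}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
Propositions~\ref{prop:compare} and~\ref{prop:growth} give $W_t\le(z+1)^2n\Lambda_t^z$. Exponentiate Proposition~\ref{prop:load} and sum over $i$.
\end{proof}

By~\eqref{eq:jensen} and $\Lambda_t\le\opt$, Lemma~\ref{lem:moment} gives, in each mode,
\begin{equation}\label{eq:master}
\topk_k(\ell)\le\frac{\ln(n/k)+z+2\ln(z+1)}{\lambda}\cdot\opt .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
For $z\ge2$ we have
\[
\frac1{\mu_1}=\frac{(z+1)^2}{z^2+z-1}\le1+\frac1z+\frac2{z^2}\le1+\frac2z\le2
\]
and $2\ln(z+1)\le1.1z$. Now apply~\eqref{eq:master}, and use~\eqref{eq:harm} for the majorization statement.
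\end{proof}

\begin{proof}[Proof of the first and third upper bounds in Theorem~\ref{thm:main}]
Put $L=\ln n$. In mode (D) we have $1/\lambda=1+1/z+O(z^{-2})$. With $z=\sqrt L$, the ratio in~\eqref{eq:master} for $k=1$ is $L+2\sqrt L+O(\ln L)$.

In mode (I) we have $\lambda=\ln2-1/z+O(z^{-2})$. With $z=\sqrt{\log_2n}$, the ratio is
\[
\log_2n+\frac{\log_2n}{z\ln2}+\frac z{\ln2}+O(\ln L)=\log_2n+\frac2{\ln2}\sqrt{\log_2n}+O(\ln L).\qedhere
\]
\end{proof}

\section{Randomized Policies and Indivisible Jobs}\label{sec:round}

Rounding each job independently is too noisy to keep the leading constant. We use the following theorem instead.

\begin{fact}[Kulkarni, Reis and Rothvoss~\cite{KRR24}]\label{fact:krr}
For all $n$ and $T$ there is a randomized online algorithm with the following property. It receives vectors $v_1,\dots,v_T\in\R^n$ that are fixed in advance and satisfy $\|v_u\|_2\le1$, and it chooses signs $s_u\in\{\pm1\}$. For every $t\le T$ and every unit vector $a$, we have $\|\ip{a}{\sum_{u\le t}s_uv_u}\|_{\psi_2}\le10$.
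\end{fact}

The horizon need not be known. An online sign algorithm is a family of distributions on $\{\pm1\}^t$, one for each finite input sequence, that is consistent under taking prefixes. These families form a compact set in the product topology. For each $T$, those with the guarantee up to time $T$ form a nonempty closed subset, and the subsets are nested. So one family works for all $T$.

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Let $f_t$ be the vector of fractions of job $t$, and let $p_t$ be its sizes. Round the partial sums of $f_t$ down to multiples of $2^{-t}$. This gives a probability vector whose entries are multiples of $2^{-t}$ and whose support lies within that of $f_t$. Each entry changes by at most $2^{-t}$. Up to time $t$, this changes any machine's load by at most $\sum_{u\le t}2^{-u}\cdot2\Lambda_u\le2\Lambda_t$.

Run an independent copy of the algorithm in Fact~\ref{fact:krr} for each pair $(g,b)$ of integers with $b\ge1$. For job $t$, let $g=\lceil\log_2\Lambda_t\rceil$, and process the levels $b=t,t-1,\dots,1$ in turn.

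At level $b$ the entries are multiples of $2^{-b}$ that sum to $1$. So an even number of them are odd multiples; pair those up by a fixed rule. For each pair $(i,j)$, give copy $(g,b)$ the vector
\[
\frac{p_t(i)e_i-p_t(j)e_j}{\sqrt2\cdot2^{g+1}},
\]
which has norm at most $1$. If the sign returned is $s$, add $s2^{-b}$ to entry $i$ and subtract it from entry $j$. The entries stay nonnegative, their support does not grow, and they become multiples of $2^{-(b-1)}$. After level $1$ the job is assigned to a single machine.

The inputs to copy $(g,b)$ depend only on the instance and on the copies $(g,b')$ with $b'>b$. Conditioned on those copies, the inputs are fixed in advance, so Fact~\ref{fact:krr} applies. Hence copy $(g,b)$ changes a given machine's load by a quantity of $\psi_2$-norm at most $10\sqrt2\cdot2^{g+1}2^{-b}$.

Sum this over $b\ge1$ and $g\le\lceil\log_2\Lambda_t\rceil$. By the triangle inequality the total has norm at most $80\sqrt2\,\Lambda_t$. The initial rounding adds at most $2\Lambda_t/\sqrt{\ln2}$. The sum is less than $120\Lambda_t$.
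\end{proof}

\begin{proof}[Proof of the second upper bound in Theorem~\ref{thm:main}]
Run mode (P), which is deterministic, and round its output by Lemma~\ref{lem:round}. Let $\Lambda$ be the final scale and put $Y_i=(\ell'(i)-\ell(i))/\Lambda$. Since $\lambda Y_i\le(Y_i/120)^2+60^2$, we have $\E e^{\lambda Y_i}\le2e^{3600}$. By~\eqref{eq:jensen}, concavity of the logarithm and Lemma~\ref{lem:moment},
\[
\E\,\topk_1(\ell')\le\frac\Lambda\lambda\ln\sum_ie^{\lambda\ell(i)/\Lambda}\,\E e^{\lambda Y_i}\le\frac{\ln n+z+2\ln(z+1)+O(1)}{\lambda}\cdot\opt .
\]
Here $1/\lambda=1+2/z+O(z^{-2})$. Take $z=\sqrt{2\ln n}$.
\end{proof}

\section{Adversarial Sequences and Lower Bounds}\label{sec:lower}

\subsection{Rounds with a Shared Reserve}

Fix integers $T,m\ge1$ with $Tm\le n/2$, and reals $\beta>0$, $\rho>1$ and $\alpha\in(0,1/2]$. Put
\[
\theta=1-\alpha,\qquad\gamma=\frac n{n-Tm},\qquad\sigma_j=\rho^j .
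\]
The \emph{reserve} starts as $R_0=[n]$. Round $j\in[T]$ begins by removing a uniformly random set $A$ of $m$ machines from $R_{j-1}$, which leaves $R_j$. The \emph{active set} $A$ shrinks during the round, and $a$ denotes its current size.

A \emph{spillable job of quantity $q$} has size $q$ on the machines of $A$, size $q\beta|R_j|/a$ on the machines of $R_j$, and infinite size elsewhere. If a fraction $f$ of it goes to $R_j$, we say that quantity $fq$ is \emph{spilled}. Spilling quantity $q'$ raises the average load of $R_j$ by $\beta q'/a$. The rest of the job raises the average load of $A$ by $(q-q')/a$.

We use two kinds of rounds. Each kind has a \emph{depth} $h$ and a \emph{gain} $g$.

\medskip\noindent\textbf{Triangular rounds.}
Fix $k<m$. For $a=m,m-1,\dots,k+1$, release a spillable job of quantity $\sigma_j$, and then retire a uniformly random machine from $A$. Put $h=g=H_m-H_k$.

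\medskip\noindent\textbf{Tournament rounds.}
These are for deterministic policies. Let $m=2^Da_0$. For $a=m,m/2,\dots,2a_0$, do the following.
\begin{enumerate}
\item Release a spillable job of quantity $\alpha\sigma_ja/2$.
\item Sort $A$ by current load and pair consecutive machines.
\item For each pair, release an indivisible job of size $\theta\sigma_j$ that only those two machines can run. Keep the machine that receives it, and retire the other.
\end{enumerate}
Put $h=D/2$ and $g=\alpha h+\theta D$.

\medskip
In the indivisible models we cut each spillable job into $N$ equal pieces. The analysis of the policy is unchanged. In hindsight, whole pieces can follow any fractional schedule up to an additive error that vanishes as $N\to\infty$. This error is uniform, because the number of jobs and their finite sizes are bounded in terms of the other parameters. It multiplies the bound on $\opt$ below by a factor arbitrarily close to $1$, and we suppress it. In particular, triangular rounds give the same lower bound for $\CR^{\rm rand}_n$ as for $\CR_n^{\rm div}$.

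\subsection{The Hindsight Solution and the Policy}

\begin{lemma}[Hindsight Solution]\label{lem:off}
Suppose that
\begin{equation}\label{eq:cond}
\gamma\beta h\Big(\alpha+\frac{\alpha^2(1+\alpha)}{2\ln\rho}\Big)\le\theta .
\end{equation}
Then for every $j$ and every outcome, the sequence formed by the first $j$ rounds has $\opt\le\theta\sigma_j$.
\end{lemma}

\begin{proof}
Give each machine retired in round $u\le j$ the following work, all released while that machine was active. In a triangular round, give it the job released just before it retired. In a tournament round, give it its pair's job and quantity $\alpha\sigma_u$ of the spillable job from the same step. This assigns all the work, and puts load $\sigma_u$ on each such machine. In both kinds of round, the sum of $1/a$ over the retired machines is $h$, where $a$ is the size of the active set just before the retirement.

Next, move quantity $(\sigma_u-\theta\sigma_j)^+$ of each such machine's spillable work to the reserve $R_j\subseteq R_u$, and spread it evenly. This is possible because that quantity is at most $\alpha\sigma_u$. Every retired machine now has load at most $\theta\sigma_j$. Since $|R_u|/|R_j|\le\gamma$, every machine of $R_j$ has load at most
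\[
\gamma\beta h\sum_{u\le j}(\sigma_u-\theta\sigma_j)^+\le\gamma\beta h\,\sigma_j\sum_{i\ge0}(\rho^{-i}-\theta)^+ .
\]
Bound the last sum by its first term plus an integral, and use $\ln(1/\theta)\ge\alpha+\alpha^2/2$:
\[
\sum_{i\ge0}(\rho^{-i}-\theta)^+\le\alpha+\frac{\alpha-\theta\ln(1/\theta)}{\ln\rho}\le\alpha+\frac{\alpha^2(1+\alpha)}{2\ln\rho}.
\]
By~\eqref{eq:cond}, the machines of $R_j$ also have load at most $\theta\sigma_j$. All other machines are empty.
\end{proof}

Let $d_j$ be the expected average load of $R_j$ at the end of round $j$, and let $d_0=0$.

\begin{lemma}[The Reserve Fills Up]\label{lem:on}
Assume~\eqref{eq:cond}. For triangular rounds, suppose the policy guarantees $\E\,\topk_k(\ell)\le r\cdot\opt$, and put $r'=r$. For tournament rounds, suppose it is deterministic and guarantees $\topk_1(\ell)\le r\cdot\opt$, and put $r'=r(1+1/a_0)$. Then for all $j\in[T]$,
\[
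d_j\le r'\theta\sigma_j\qquad\text{and}\qquad d_j\ge(1+\beta)d_{j-1}+\beta\sigma_j(g-r'\theta).
\]
\end{lemma}

\begin{proof}
The sequence could end after round $j$. So by Lemma~\ref{lem:off}, the guarantee bounds the objective at that time by $r\theta\sigma_j$. For triangular rounds this holds in expectation, because the sequence is drawn independently of the policy. For tournament rounds it holds on every outcome. Since $|R_j|\ge n/2\ge m$, the first inequality follows.

At the start of round $j$, both $A$ and $R_j$ have expected average load $d_{j-1}$, because the split is uniformly random. Let $\phi$ be the expected sum, over the spillable jobs of the round, of the spilled quantity divided by $a$. Then
\begin{equation}\label{eq:reserve}
d_j=d_{j-1}+\beta\phi .
\end{equation}

In a triangular round, a uniformly random retirement does not change the expected average load of $A$. So the last $k$ active machines have expected average load $d_{j-1}+h\sigma_j-\phi$. This is at most $r\theta\sigma_j$.

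In a tournament round, the spillable jobs raise the expected average load of $A$ by $\alpha h\sigma_j-\phi$ in total. Consider a pairing step. The load differences within consecutive pairs sum to at most the makespan, which is at most $r\theta\sigma_j$. So the lighter members of the pairs have average load at least that of $A$ minus $r\theta\sigma_j/a$. Each kept machine is at least as loaded as the lighter member of its pair, and it then gains $\theta\sigma_j$. There are $D$ steps, and $\sum1/a\le1/a_0$ over these steps. Hence the last active machines have expected average load at least
\[
d_{j-1}+(\alpha h+\theta D)\sigma_j-\phi-r\theta\sigma_j/a_0 .
\]
This too is at most $r\theta\sigma_j$.

In both cases $\phi\ge d_{j-1}+\sigma_j(g-r'\theta)$. Substitute this in~\eqref{eq:reserve}.
\end{proof}

\subsection{Choosing the Parameters}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:main} and~\ref{thm:topk}]
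Let $L=\ln(n/k)$ be large, with $k=1$ for Theorem~\ref{thm:main}. A policy that is $r$-competitive for $\topk_k$ satisfies the hypothesis of Lemma~\ref{lem:on}, since $\opt_k\le\opt$.

For triangular rounds take $m=\lfloor n/L^4\rfloor$, so that $h=L-O(\ln L)$. For tournament rounds take $a_0=\lceil L\rceil$ and $D=\lfloor\log_2(n/(L^4a_0))\rfloor$, so that $D=\log_2n-O(\ln L)$. In both cases $m\le n/L^4$ and $h=\Theta(L)$. Set
\[
\beta=L^{-2},\qquad\rho=1+\beta,\qquad T=\lceil L^3\rceil,\qquad\alpha=\sqrt{2/h}-3/h .
\]
Then $\gamma=1+O(1/L)$, $\beta/\ln\rho=1+O(L^{-2})$ and $\beta h\alpha=O(L^{-3/2})$. Also $h\alpha^2/2=1-3\sqrt{2/h}+O(1/L)$. So the left side of~\eqref{eq:cond} is
\[
(1+\alpha)\frac{h\alpha^2}2+O(1/L)=1-2\sqrt{2/h}+O(1/L).
\]
The right side is at least $1-\sqrt{2/h}$. Thus~\eqref{eq:cond} holds for large $L$.

Since $\sigma_j=(1+\beta)\sigma_{j-1}$, Lemma~\ref{lem:on} gives
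\[
\frac{d_j}{\sigma_j}\ge\frac{d_{j-1}}{\sigma_{j-1}}+\beta(g-r'\theta).
\]
Therefore $r'\theta\ge d_T/\sigma_T\ge T\beta(g-r'\theta)$. As $T\beta\ge L$, this yields $r'\ge(1-1/L)\,g/\theta$.

For triangular rounds, $g/\theta\ge h(1+\alpha)=h+\sqrt{2h}-3$. Hence $r\ge L+\sqrt{2L}-O(\ln L)$.

For tournament rounds, $g/\theta\ge D+\alpha h=D+\sqrt D-3$, and $r\ge(1-1/L)r'$. Hence $r\ge\log_2n+\sqrt{\log_2n}-O(\ln L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Let $L=\ln n$ and $r=(1+\eta)L$. Use triangular rounds with $k=1$ and $m=\lfloor n/L^4\rfloor$, so that $L-4\ln L-1\le h\le L$. Set
\[
\alpha=3\eta,\qquad\rho=e^\alpha,\qquad\beta=\frac1{8h\alpha},\qquad T=\lceil L\rceil .
\]
The left side of~\eqref{eq:cond} is at most $2\beta h\cdot2\alpha=1/2\le\theta$, so Lemma~\ref{lem:on} applies. For large $n$, using $\eta L\ge\sqrt L$,
\[
g-r\theta\ge h-(1-2\eta)L\ge\eta L .
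\]
So $d_j\ge d_{j-1}+\beta\eta L\sigma_j$. Since $\alpha T\ge1$, we have $\sum_{j\le T}\sigma_j\ge\sigma_T/(2\alpha)$. It follows that
\[
d_T\ge\frac{\eta L\,\sigma_T}{16h\alpha^2}\ge\frac{\sigma_T}{144\eta}.
\]
The reserve contains at least half of the machines, so $\E\,\topk_n(\ell)\ge d_T/2$. Also $\opt\le\sigma_T$ by Lemma~\ref{lem:off}. Hence $B\ge1/(288\eta)$.
\end{proof}

\appendix

\section{Deferred Proofs}\label{app}

We have $\topk_k(y)=\max\{\ip wy:0\le w\le\mathbf 1/k,\ \|w\|_1\le1\}$ for $y\ge0$. Hence
\begin{equation}\label{eq:dual}
\ip wy\le\topk_k(y)\cdot\max\{\|w\|_1,\ k\|w\|_\infty\}\qquad\text{for all }w,y\ge0 .
\end{equation}

\subsection{Top-$k$ Norms}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:topk}]
We modify mode (D) by capping the weights. Let $\Lambda_t$ now be $\opt_k$ for the first $t$ requests. Let $\lambda=\mu_1$, let $C$ be as in Proposition~\ref{prop:growth} with $c=1$, and define the cap $\kappa_t=Cn\Lambda_t^z/k$.

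Raise the floor as before. Then choose $x_t\in K_t$ to minimize the convex function
\[
\Psi_t(x)=\sum_i\int_0^{x(i)}\min\{w_t^-(i)e^{\lambda s/\Lambda_t},\ \kappa_t\}\,ds ,
\]
and set $w_t(i)=\min\{w_t^-(i)e^{\lambda x_t(i)/\Lambda_t},\kappa_t\}$. The cap rises at least as fast as the floor. So $w_t^-(i)\le\kappa_t$, and weights still never decrease.

Define $x_t'(i)\in[0,x_t(i)]$ by $w_t(i)=w_t^-(i)e^{\lambda x_t'(i)/\Lambda_t}$. Let $Q_t=\sum_i(x_t(i)-x'_t(i))$ be the load placed at the cap. Put
\[
G_t=\frac{\lambda}{\Lambda_t}\Psi_t(x_t)=\sum_i\big(w_t(i)-w_t^-(i)\big)+\frac{\lambda\kappa_t}{\Lambda_t}Q_t ,
\]
and $S_t=\sum_{u\le t}G_u$. Then $\|w_t\|_1\le n\Lambda_t^z+S_t$.

The gradient of $\Psi_u$ at $x_u$ is $w_u$, so~\eqref{eq:step} still holds. Sum it against an optimal solution for the first $t$ requests and apply~\eqref{eq:dual}:
\[
\sum_{u\le t}\frac{\Lambda_u}{\Lambda_t}G_u\le\mu_1\max\{n\Lambda_t^z+S_t,\ Cn\Lambda_t^z\}.
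\]
Proposition~\ref{prop:growth} now gives $S_t\le Cn\Lambda_t^z$ for all $t$.

Let $\Lambda$ be the final scale. The proof of Proposition~\ref{prop:load} applies to the amounts $x'_u$. Together with the cap, it gives
\[
\sum_ux'_u(i)\le\frac\Lambda\lambda\big(z+\ln(Cn/k)\big)\qquad\text{for every }i .
\]
For the load placed at the cap, put $Y(v)=\sum_{u:\Lambda_u\le v}\Lambda_u^{z-1}Q_u$. We have $G_u\ge(\lambda Cn/k)\Lambda_u^{z-1}Q_u$, so the bound on $S_t$ gives $Y(v)\le kv^z/\lambda$. Therefore
\[
\sum_uQ_u=\Lambda^{1-z}Y(\Lambda)+(z-1)\int_0^\Lambda v^{-z}Y(v)\,dv\le\frac{zk\Lambda}\lambda .
\]
This load adds at most $z\Lambda/\lambda$ to $\topk_k$. Altogether,
\[
\topk_k(\ell)\le\frac{L+2z+2\ln(z+1)}{\mu_1}\cdot\opt_k .
\]
Take $z=\sqrt{L/2}$.
\end{proof}

\subsection{A Known Optimum}

\begin{proof}[Proof of Proposition~\ref{prop:known}]
We may assume $\Lambda>0$. Put $L=\ln(n/k)$ and $\varphi(s)=\min\{e^{s/\Lambda},n/k\}$. Define
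\[
\Phi(s)=\int_0^s\varphi=\Lambda(\varphi(s)-1)+\frac nk(s-\Lambda L)^+ .
\]
Choose each $x_t\in K_t$ to minimize $\sum_i\Phi(\ell_{t-1}(i)+x(i))$.

Let $w(i)=\varphi(\ell(i))$ be the final prices, and let $(y_t)$ be an optimal solution. By convexity, optimality and monotonicity of $\varphi$, step $t$ raises $\sum_i\Phi$ by at most $\ip w{y_t}$. We also have $k\|w\|_\infty\le n\le\|w\|_1$. So~\eqref{eq:dual} gives $\sum_i\Phi(\ell(i))\le\Lambda\|w\|_1$.

Substituting the formula for $\Phi$, this reads $\sum_i(\ell(i)-\Lambda L)^+\le k\Lambda$. Hence $\topk_k(\ell)\le(L+1)\Lambda$.
\end{proof}

\end{document}
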